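# Near-optimal bounds in the idempotent theorem and in Littlewood's problem modulo a prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a subset of a finite abelian group with Wiener norm at most $M$ is a signed sum of $\exp(M^{1+o(1)})$ cosets. The previous bound was $\exp(M^{4+o(1)})$. We also show that every $A\subset\mathbb Z/p\mathbb Z$ with $|A|\le p/2$ has Wiener norm at least $(\log|A|)^{1-o(1)}$. The previous bound for dense sets was $(\log p)^{1/2-o(1)}$. Finally, a subset of $[1,N]$ that is balanced on long progressions has an exponential sum of $L^1$ norm at least $(\log N)^{2-o(1)}$, so Beatty sequences are essentially extremal among such sets. All three exponents are best possible.

## 1. Introduction

Let $G$ be a finite abelian group with dual group $\Gamma$. For $u:G\to\mathbb C$ put
$$\hat u(\chi)=\mathbb E_{x\in G}\,u(x)\overline{\chi(x)},\qquad \|u\|_W=\sum_{\chi\in\Gamma}|\hat u(\chi)|.$$
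The second quantity is the Wiener norm. For finite $A\subset\mathbb Z$ put $S_A(\theta)=\sum_{n\in A}e(n\theta)$, where $e(x)=e^{2\pi ix}$.

Wooley [W] proved that $\|S_A\|_1\ll(\log N)^2$ when $A$ is the part in $[1,N]$ of a Beatty sequence of finite Diophantine type. He asked whether $O(\log N)$ holds, and Chen [Ch] gave an example where $(\log N)^2$ is attained. One of Chen's two logarithms comes from the Dirichlet kernel. The other is the Wiener norm of a pattern modulo $q$.

Is this second logarithm special to Beatty sequences, or is it the price of any failure of periodicity? This leads to two long-standing problems.

**The quantitative idempotent theorem.** How many cosets are needed to build a set with $\|1_A\|_W\le M$? This is the quantitative form of Cohen's theorem [Co]. Green and Sanders [GS] obtained $\exp\exp(O(M^4))$. Sanders improved this to $\exp(M^{4+o(1)})$ [S4], and to $\exp(M^{3+o(1)})$ in $\mathbb F_2^n$ [S3]. Intervals in $\mathbb Z/p\mathbb Z$ show that $\exp(cM)$ cosets can be necessary.

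**Littlewood's problem modulo a prime.** For $A\subset\mathbb Z/p\mathbb Z$ with $|A|\le p/2$, one expects $\|1_A\|_W\gg\log|A|$, as holds over $\mathbb Z$ [K, MPS]. For sets of density bounded away from zero, Green and Konyagin [GK] proved the lower bound $(\log p)^{1/3-o(1)}$, and Sanders [S1] proved $(\log p)^{1/2-o(1)}$. Konyagin and Shkredov [KS] proved the expected bound when $|A|\le\exp((\log p/\log\log p)^{1/3})$. For sets of arbitrary size, [S4] gives $(\log|A|)^{1/4-o(1)}$.

We obtain the optimal exponent in both problems.

**Theorem 1.** *Let $G$ be a finite abelian group and let $A\subset G$ satisfy $\|1_A\|_W\le M$, where $M\ge1$. Then*
$$1_A=\sum_{j=1}^n\pm1_{x_j+H_j},\qquad n\le\exp\big(CM\log^9(2M)\big),$$
*where $C$ is absolute and at most $2M$ distinct subgroups $H_j$ occur.*

**Theorem 2.** *If $p$ is prime and $A\subset\mathbb Z/p\mathbb Z$ has $3\le|A|\le p/2$, then*
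$$\|1_A\|_W\gg\frac{\log|A|}{(\log\log|A|)^6}.$$

The method also answers the question raised by Chen's example.

**Theorem 3.** *Let $0<\delta<1/2$ and $A\subset\{1,\dots,N\}$, with $N$ sufficiently large.*

*(a) Suppose $\|S_A\|_1\le K\log N$, where $K\ge3$. Then on some interval of $\lfloor\sqrt N\rfloor$ integers in $[1,N]$, the set $A$ agrees with a set of period at most $\exp(C_\delta K\log^6K)$, except at a proportion at most $\delta$ of the points.*

*(b) Fix $0<c<1/4$. Suppose $A$ has density in $[\delta,1-\delta]$ on every progression in $[1,N]$ with difference at most $N^c$ and at least $N^{1/4}$ terms. Then*
$$\|S_A\|_1\gg_{c,\delta}\frac{(\log N)^2}{(\log\log N)^6}.$$

If $\alpha>1$ and $\operatorname{dist}(q/\alpha,\mathbb Z)\gg q^{-k}$, then Weyl's criterion shows that $\{\lfloor\alpha m+\beta\rfloor\}$ satisfies the hypothesis of (b) for $c<1/(4k)$ and some $\delta>0$. Wooley's upper bound therefore shows that both parts are sharp, apart from the factors $\log^6K$ and $(\log\log N)^6$.

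For fixed $K$, a recent preprint of Alsalem [A] proves the inverse Littlewood conjecture, a global structure theorem. It also addresses Wooley's question. The point of Theorem 3 is the dependence on $K$.

We do not remove the lower-order logarithmic factors, so the exact bound $\gg\log|A|$ is not proved here. Also, [GS] and [S4] allow all integer-valued functions, whereas Theorem 1 concerns sets.

### Method and credit

The main new result is Proposition 6. It gives one measure $\mu$, of entropy cost $M^{1+o(1)}$, such that every *nonnegative* function with Fourier coefficients under a given majorant of mass $M$ has $\mu$-variance much smaller than its $\mu$-mean. Its key step is Lemma 7, which applies Markov's polynomial inequality to a random Riesz product designed to decrease the function. A second new step, Lemma 10, stops rounding errors from growing exponentially in the induction for Theorem 1.

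Several ideas are borrowed.

- The use of almost-periods of a smoothed indicator comes from [GK], and the removal of one subgroup at a time from [GS].
- Treating a Riesz product as a polynomial in its parameter goes back to work of Drury, Méla and Pisier. Dissociativity relative to a measure is used in [S2].
- Property (P1) below is the usual passage to a proper progression, and (P2) is analogous to the radial isotropic position of Barthe and Forster.
- Lemma 10 uses the shattering idea behind the Sauer–Shelah lemma.
- The use of Hardy's inequality in Section 7 is in the spirit of Hanson [H].

The only deep result we quote is Sanders's Bogolyubov–Ruzsa theorem, stated in Section 5.

## 2. Models and the regularity statement

We write $\Gamma$ additively. The $L^2$ norm and inner product on $G$ use the uniform probability measure, and $m_H$ is the uniform probability measure on a subgroup $H$. For a probability measure $\mu$ put
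$$\hat\mu(\chi)=\int\chi\,d\mu,\qquad (u*\mu)(x)=\int u(x+h)\,d\mu(h).$$
Thus $\widehat{u*\mu}=\hat u\hat\mu$ and $\int u\,d\mu=\sum\hat u\hat\mu$. We use freely that $\|u\|_\infty\le\|u\|_W$ and $\|uv\|_W\le\|u\|_W\|v\|_W$.

From now on $M\ge M_0$, where $M_0$ is a sufficiently large absolute constant, and
$$e^{-M}\le\varepsilon\le1/M,\qquad D=\log(1/\varepsilon),\qquad\eta=\varepsilon^{10},\qquad P=\eta^{-4}.$$

A **model** of dimension $d\ge0$ is a subgroup $\Sigma\le\Gamma\times\mathbb R^d$ whose projection to $\mathbb R^d$ is a lattice of full rank. Given a model, define
$$\|\chi\|=\min\{|\xi|:(\chi,\xi)\in\Sigma\},\qquad \mathcal N(R)=\{\chi:\|\chi\|\le R\},\qquad\rho(\Sigma)=\sum_{(\chi,\xi)\in\Sigma}e^{-\pi|\xi|^2}.$$
Here $\min\emptyset=\infty$. The function $\|\cdot\|$ is even and subadditive, and $\mathcal N(0)$ is a subgroup.

**Lemma 4.** *Each of the following operations produces a model and increases no $\|\chi\|$.*

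*(a) Apply an invertible linear map $\Phi$ of operator norm at most $1$ to the second coordinate. This multiplies $\rho$ by at most $|\det\Phi|^{-1}$.*

*(b) Adjoin $\gamma\in\Gamma$, by passing to $\{(\chi+n\gamma,(\xi,n)):(\chi,\xi)\in\Sigma,\ n\in\mathbb Z\}$. This raises the dimension by one, multiplies $\rho$ by at most $2$, and makes $\|\gamma\|\le1$.*

*(c) Given $(0,v)\in\Sigma$ with $v\ne0$, project the second coordinate orthogonally onto $v^\perp$. This lowers the dimension by one and multiplies $\rho$ by at most $e\cdot\max(1,|v|)$.*

*Proof.* Let $\Lambda$ be the projected lattice. By Poisson summation,
$$\rho(\Sigma)=\frac{|\mathcal N(0)|}{\det\Lambda}\sum_{y\in\Lambda^*}e^{-\pi|y|^2}.$$
The inverse transpose of $\Phi$ shortens no vector, which gives (a). Part (b) holds because $\sum_ne^{-\pi n^2}\le2$.

For (c), first use (a) to shrink the direction of $v$ until $|v|\le1$. Each element $(\chi,\xi')$ of the projected model then has a preimage $(\chi,\xi)$ with $|\xi|^2\le|\xi'|^2+1/4$, and $e^{\pi/4}<e$. ∎

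By (a),
$$|\mathcal N(R)|\le e^\pi R^d\rho(\Sigma)\qquad(R\ge1).\tag{1}$$

The next lemma is a standard Følner construction.

**Lemma 5.** *Let $d\le1/\eta$ and $R>0$. There is a nonempty $F\subset\mathcal N(PR/4)$ such that the probability measure $\nu$ with density $|F|^{-1}|\sum_{\psi\in F}\psi(x)|^2$ with respect to $m_G$ satisfies $0\le\hat\nu\le1$ and*
$$\hat\nu=1\text{ on }\mathcal N(0),\qquad\hat\nu\ge1-\eta\text{ on }\mathcal N(R),\qquad\hat\nu=0\text{ off }\mathcal N(PR/2).$$

We call $\nu$ a **kernel at radius $R$**.

*Proof.* A ball of radius $nR$ in $\mathbb R^d$ is covered by $(4n+1)^d$ balls of radius $R/2$. Hence $|\mathcal N(nR)|\le(4n+1)^d|\mathcal N(R)|$.

For $n_0=\lfloor\eta^{-3}\rfloor$ we have $(1+\eta)^{n_0-1}>(4n_0+1)^d$. So some $1\le n<n_0$ has $|\mathcal N((n+1)R)|\le(1+\eta)|\mathcal N(nR)|$. Take $F=\mathcal N((n+1)R)$. Then
$$\hat\nu(\chi)=|F\cap(F+\chi)|/|F|.$$
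For $\chi\in\mathcal N(R)$ the intersection contains $\mathcal N(nR)$. The other assertions are immediate. ∎

Call a nonempty set $\Delta\subset\Gamma$ **admissible** if some model of dimension at most $M$ has $\Delta\subset\mathcal N(1/M)$ and $\rho\le e^M|\Delta|$.

**Proposition 6.** *Let $a:\Gamma\to[0,\infty)$ satisfy $\sum a(\chi)\le M$, and let $\Delta$ be admissible. There are a probability measure $\mu$ on $G$ and a set $B\subset G$ with the following properties.*

1. *$\hat\mu\ge0$ everywhere, and $\hat\mu\ge1-M^{-2}$ on $\Delta$.*
2. *$|G|/|B|\le|\Delta|\exp(CMD^3\log^3M)$, and $\mu$ is supported on the subgroup generated by $B$.*
3. *If $|\hat u|\le a$ and $h\in B$, then $|u*\mu(x+h)-u*\mu(x)|\le1/10$ for all $x$.*
4. *If $u\ge0$ and $|\hat u|\le a$, then*
$$\int u^2\,d\mu-\Big(\int u\,d\mu\Big)^2\le\frac1{10}\int u\,d\mu+\varepsilon.$$

Part 4 applies to every translate of $u$, since translation preserves $|\hat u|$.

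## 3. A sampling lemma for nonnegative functions

For a finite list $I$ of characters, let $\Sigma_I$ be obtained by adjoining them to $\Sigma$ one at a time. Write $\|\cdot\|_I$ for its norm.

**Lemma 7.** *Let $\Sigma$ have dimension at most $M^5$, and let $R\ge P$. Let $\mu$ be a probability measure with $\hat\mu\ge0$ and $\hat\mu=0$ off $\mathcal N(R)$. Let $u\ge0$ satisfy $\|u\|_W\le M$, and suppose*
$$m:=\sum_{\chi\notin\mathcal N(R)}|\hat u(\chi)|>0.$$
*For each integer $1\le k\le M^5$ there are a list $I$ with $|I|\le k-1$ and a kernel $\nu$ of $\Sigma_I$ at radius $2R$ such that*
$$\int\big(u^2-(u*\nu)^2\big)\,d\mu\le1800D^2\,\frac mk\int u\,d\mu+\varepsilon^5,\qquad\Big|\int(u-u*\nu)\,d\mu\Big|\le\varepsilon^9.$$

*Proof.* For each list $I$ of length at most $k$, fix a kernel $\nu_I$ of $\Sigma_I$ at radius $2R$. Put
$$\operatorname{Sp}(I)=\mathcal N(R)+\sum_{\gamma\in I}\{-\gamma,0,\gamma\}.$$
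Elements of this set have $\|\chi\|_I\le R+|I|\le2R$, so $\hat\nu_I\ge1-\eta$ on it. In particular, the second conclusion holds for every $I$.

The function
$$w_I=\sum_{\chi\notin\operatorname{Sp}(I)}\hat u(\chi)(1-\hat\nu_I(\chi))\chi$$
is real, and
$$\|w_I\|_W\le m,\qquad\|w_I-(u-u*\nu_I)\|_\infty\le M\eta.\tag{2}$$

*A random Riesz product.* Start with $I_0$ empty. Given $I_i$, write $w=w_{I_i}$. With probability $|\hat w(\gamma)|/m$, append $\gamma$ to obtain $I_{i+1}$, and define
$$X_{i+1}(x)=\operatorname{Re}\Big(\frac{\hat w(\gamma)}{|\hat w(\gamma)|}\gamma(x)\Big).$$
With the remaining probability put $I_{i+1}=I_i$ and $X_{i+1}=0$. The conditional expectation of $X_{i+1}$ given the past is $w_{I_i}/m$.

For $0\le i\le k$ define the random function $Q_i(t)=\prod_{j\le i}(1-tX_j)$ on $G$. We claim that for complex $|t|\le1$,
$$\Big|\int\chi\,Q_i(t)\,d\mu\Big|\le1_{\operatorname{Sp}(I_i)}(\chi).\tag{3}$$

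Let $Q_i^+=\prod_{\gamma\in I_i}(1+\operatorname{Re}\gamma)\ge0$. Expanding into characters and using $\hat\mu\ge0$, we get
$$\Big|\int\chi\,Q_i(t)\,d\mu\Big|\le\int\chi\,Q_i^+\,d\mu\le\int Q_i^+\,d\mu.$$
The middle integral vanishes for $\chi\notin\operatorname{Sp}(I_i)$. Every appended character lies outside the current set $\operatorname{Sp}(I_i)$. So the last integral never changes, and it equals $1$. This proves (3).

*The product decreases $u$.* Let $0\le t\le1$, so that $Q_i(t)\ge0$, and write $\nu=\nu_{I_i}$. By Jensen's inequality we have, pointwise,
$$u\,(u-u*\nu)\ge\tfrac12\big(u^2-(u*\nu)^2\big)\ge\tfrac12\big(u^2-u^2*\nu\big).$$
By (3), $|\int(u^2-u^2*\nu)Q_i(t)\,d\mu|\le\eta\|u^2\|_W\le M^2\eta$. Together with (2), this gives
$$\int u\,w_{I_i}Q_i(t)\,d\mu\ge-2M^2\eta.\tag{4}$$

Consider the polynomial $p(t)=\mathbb E\int u\,Q_k(t)\,d\mu$. Telescoping gives
$$p(t)=\int u\,d\mu-\frac tm\sum_{i=0}^{k-1}\mathbb E\int u\,w_{I_i}Q_i(t)\,d\mu.\tag{5}$$
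Since $u\ge0$, (4) and (5) show that
$$0\le p(t)\le\int u\,d\mu+\frac{2kM^2\eta}m\qquad(0\le t\le1).$$

*Markov's inequality.* By (3), $|p|\le M$ on the unit disc, so each coefficient of $p$ has modulus at most $M$. Truncate $p$ at degree $n=\lceil\log_2(1/\eta)\rceil\le15D$. This changes it by at most $M\eta$ on $[0,1/2]$.

Markov's inequality says that a real polynomial $q$ of degree at most $n$ satisfies $|q'(0)|\le4n^2\max_{[0,1/2]}|q|$. Since $m/k\le M$, we obtain
$$\frac1k\sum_{i=0}^{k-1}\mathbb E\int u\,w_{I_i}\,d\mu=-\frac mk\,p'(0)\le4n^2\Big(\frac mk\int u\,d\mu+3M^2\eta\Big).$$
For some outcome $I=I_i$ with $i<k$, the integral $\int uw_I\,d\mu$ is at most the right side. Finally,
$$u^2-(u*\nu_I)^2\le2u\,(u-u*\nu_I)\le2uw_I+2M^2\eta.$$
The total additive error is $O(D^2M^2\eta)$, which is at most $\varepsilon^5$. ∎

## 4. Proof of Proposition 6

### Step 1: an extremal model

Set
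$$J=\lceil5\log_2M\rceil,\quad T=10^5JD^2,\quad R_j=P^{2j+2},\quad R_*=R_{J+1},$$
$$L=\log R_*+5,\qquad\lambda=\frac{4LT}{\log P}.$$
Since $\log P=40D$, we have $L\asymp JD$ and $\lambda\asymp J^2D^2$. In particular $T\le M^3$ and $4\lambda\le M^3$.

Let $\ell(r)=\log(1+\min(r,R_*)^2)\in[0,2L]$. Among models with $\Delta\subset\mathcal N(1/M)$, consider
$$\mathcal E(\Sigma)=\log\frac{\rho(\Sigma)}{|\Delta|}+L\dim\Sigma+\lambda\sum_\chi a(\chi)\,\ell(\|\chi\|).$$
This class of models is closed under the operations of Lemma 4. The first term is at least $-\pi$, by (1). Admissibility gives a model with $\mathcal E\le M+LM+2\lambda LM$.

Fix a model $\Sigma$, of dimension $d$, for which $\mathcal E$ is within $1$ of its infimum. Then
$$\log\frac{\rho(\Sigma)}{|\Delta|}+Ld\le3\lambda LM,\qquad d\le4\lambda M\le M^4.\tag{6}$$
No sequence of operations can decrease $\mathcal E$ by more than $1$. This has three consequences.

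**(P1)** *Each $\chi\in\mathcal N(2R_*)$ has a unique $\xi_\chi$ with $(\chi,\xi_\chi)\in\Sigma$ and $|\xi_\chi|\le2R_*$. Hence $|\xi_\chi|=\|\chi\|$, and $\xi_{\chi\pm\psi}=\xi_\chi\pm\xi_\psi$ for $\chi,\psi\in\mathcal N(R_*)$.*

Otherwise there is $(0,v)\in\Sigma$ with $0<|v|\le4R_*$. Operation (c) then changes $\mathcal E$ by at most $1+\log(4R_*)-L<-1$.

**(P2)** *For every unit vector $\omega\in\mathbb R^d$,*
$$\sum_{\chi\in\mathcal N(R_*)}a(\chi)\frac{(\xi_\chi\cdot\omega)^2}{1+|\xi_\chi|^2}\le\frac3\lambda.$$

To see this, shrink the direction $\omega$ by a factor $2$. The term $\log\rho$ rises by at most $\log2$. For $\chi\in\mathcal N(R_*)$, the quantity $\|\chi\|^2$ falls by at least $\frac34(\xi_\chi\cdot\omega)^2$. Thus $\ell(\|\chi\|)$ falls by at least $\frac34(\xi_\chi\cdot\omega)^2/(1+|\xi_\chi|^2)$. Now use $\frac43(1+\log2)<3$.

**(P3)** *For every list $I$ and $1\le j\le J$,*
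$$\sum_{\|\chi\|>R_j,\ \|\chi\|_I\le R_j/P}a(\chi)\le\frac{|I|}{2T}.$$

This is trivial if $I$ is empty. Otherwise pass to $\Sigma_I$. For each $\chi$ in the sum, $\ell(\|\chi\|)$ falls by at least $\log(P^2/2)\ge\log P$. Hence $\lambda\log P$ times the sum is at most $1+|I|(L+\log2)\le2L|I|$.

### Step 2: the measure and its almost-periods

Let $\nu$ be a kernel of $\Sigma$ at a radius $R\le R_J$, with associated set $F$. For $y\in\mathbb R^d$, let $\nu_y$ be the probability measure with density
$$|F|^{-1}\Big|\sum_{\psi\in F}e^{-i\xi_\psi\cdot y}\psi(x)\Big|^2.$$
By (P1),
$$\hat\nu_y(\chi)=\hat\nu(\chi)e^{i\xi_\chi\cdot y},\tag{7}$$
where the right side is read as zero when $\hat\nu(\chi)=0$.

Take $R=P$, let $Y$ be a standard Gaussian vector in $\mathbb R^d$, and define $\mu=\mathbb E\,\nu_Y$. Then $\hat\mu(\chi)=\hat\nu(\chi)e^{-\|\chi\|^2/2}$. Thus $\hat\mu$ is nonnegative, equals $1$ on $\mathcal N(0)$, and vanishes off $\mathcal N(R_0)$. Since $e^{-P^2/2}\le\eta$, we also have
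$$\big|\hat\mu(\chi)-e^{-\|\chi\|^2/2}\big|\le\eta\qquad\text{for all }\chi.\tag{8}$$
Part 1 follows. Part 3 holds if we define
$$B=\Big\{h:\sum_\chi a(\chi)\hat\mu(\chi)|1-\chi(h)|\le1/10\Big\}.$$

Let $\nu'$ be a kernel at radius $R_0$. For $\chi\in\mathcal N(R_0)$ we have $\int|1-\chi|\,d\nu'\le\sqrt{2\eta}$. Therefore
$$\nu'(B)\ge1-10M\sqrt{2\eta}\ge3/4.$$
The density of $\nu'$ is at most $|\mathcal N(R_*)|$. By (1) and (6),
$$\frac{|G|}{|B|}\le\frac43e^{\pi+Ld}\rho(\Sigma)\le|\Delta|e^{4\lambda LM}.$$
As $\lambda L\asymp J^3D^3$, this is the bound in part 2.

If $\psi$ is trivial on $B$, then $\hat\nu'(\psi)\ge3/4-1/4>0$, so $\psi\in\mathcal N(R_*)$. By (P1), the map $\psi\mapsto\xi_\psi$ is a homomorphism from the finite group $B^\perp$ to $\mathbb R^d$, so it is zero. Hence $\hat\mu=1$ on $B^\perp$. This means that $\mu$ is supported on the subgroup generated by $B$, and part 2 is proved.

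### Step 3: removing the distant frequencies

Let $u\ge0$ with $|\hat u|\le a$. We construct nonnegative functions $u_0=u,u_1,\dots,u_J$ with $|\hat u_j|\le a$. Write
$$m_j=\sum_{\|\chi\|>R_j}|\hat u_j(\chi)|.$$

If $m_j=0$, put $u_{j+1}=u_j$. Otherwise apply Lemma 7 to $u_j$ with $R=R_j$ and $k=\lceil Tm_j\rceil$, and put $u_{j+1}=u_j*\nu$.

In the latter case $|I|<Tm_j$, and $\hat\nu(\chi)$ vanishes unless $\|\chi\|_I\le PR_j=R_{j+1}/P$. By (P3),
$$m_{j+1}\le\frac{|I|}{2T}\le\frac{m_j}2.$$
If $Tm_j\le1$, then $I$ is empty and $m_{j+1}=0$. Since $2^{1-J}MT\le1$, it follows that $m_J=0$.

Put $v=u_J$. Its spectrum lies in $\mathcal N(R_J)$. Sum the estimates of Lemma 7, using $1800JD^2/T<1/50$. This gives
$$\operatorname{Var}_\mu u\le\operatorname{Var}_\mu v+\frac1{50}\int u\,d\mu+\varepsilon^2,\qquad\Big|\int(u-v)\,d\mu\Big|\le\varepsilon^2.\tag{9}$$

### Step 4: the remaining frequencies

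Define a real function on $\mathbb R^d$ by
$$V(y)=\sum_{\chi\in\mathcal N(R_J)}\hat v(\chi)e^{i\xi_\chi\cdot y}.$$
Using (7) with a kernel at radius $R_J$, we find $|V(y)-\int v\,d\nu_y|\le M\eta$. Thus $V\ge-M\eta$ everywhere. By (8) and (P1),
$$\Big|\int v\,d\mu-\mathbb EV(Y)\Big|\le M\eta,\qquad\Big|\int v^2\,d\mu-\mathbb EV(Y)^2\Big|\le M^2\eta.\tag{10}$$

For $0\le s\le1$ put $V_s(y)=\mathbb EV(y+\sqrt sY)+M\eta\ge0$. By (P2), for $s>0$ and each unit vector $\omega$,
$$|\partial_\omega^2V_s|\le\sum_{\chi\in\mathcal N(R_J)}a(\chi)(\xi_\chi\cdot\omega)^2e^{-s|\xi_\chi|^2/2}\le\kappa_s:=\frac3\lambda\big(1+\min(s^{-1},R_J^2)\big).$$
For every real $t$ we therefore have
$$0\le V_s(y+t\omega)\le V_s(y)+t\,\partial_\omega V_s(y)+\kappa_st^2/2.$$
Optimizing in $t$ and $\omega$ gives Glaeser's inequality $|\nabla V_s|^2\le2\kappa_sV_s$.

The heat equation gives
$$\frac d{ds}\mathbb E\big[V_s(\sqrt{1-s}\,Y)^2\big]=-\mathbb E\big|\nabla V_s(\sqrt{1-s}\,Y)\big|^2.$$
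Also $\mathbb EV_s(\sqrt{1-s}\,Y)=\mathbb EV(Y)+M\eta$ for all $s$. Integrating, we obtain
$$\operatorname{Var}V(Y)\le\big(\mathbb EV(Y)+M\eta\big)\int_0^12\kappa_s\,ds.$$
The integral equals $12(1+\log R_J)/\lambda$, which is at most $12L/\lambda=120D/T\le1/100$. Combining this with (9) and (10) proves part 4. ∎

## 5. Rounding, and the proof of Theorem 2

A function is *Boolean* if it takes values in $\{0,1\}$.

**Lemma 8.** *In Proposition 6, suppose $a(0)\ge1$, and let $H$ be the subgroup generated by $B$. Let $u:G\to[0,1]$ satisfy $|\hat u|\le a$ and $\|u-g\|_\infty\le\theta$, where $g$ is Boolean and $\varepsilon\le\theta\le1/100$. Then there is an $H$-invariant Boolean function $g'$ such that, for both $\sigma=\mu$ and $\sigma=m_H$, and for all $x$,*
$$|u*\sigma(x)-g'(x)|\le5\theta,\qquad\sigma\{h:g(x+h)\ne g'(x)\}\le6\theta.$$

*Proof.* Let $t=u*\mu(x)$. Since $u^2\ge u-\theta$, part 4 gives
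$$t-\theta-t^2\le t/10+\varepsilon.$$
If $t\le1/2$, this forces $t\le5\theta$. If $t>1/2$, apply the same argument to $1-u$. So $u*\mu$ is within $5\theta$ of a Boolean function $g'$.

By part 3, $g'$ is invariant under $B$, and hence under $H$. By part 2, $(u*\mu)*m_H=u*m_H$, which gives the first bound for $m_H$. The probability in the second bound equals $|g*\sigma(x)-g'(x)|$, and this is at most $6\theta$. ∎

To find admissible sets, we use the following case of [S2, Theorem 1.1].

**Theorem (Sanders).** *If $X$ is a nonempty finite subset of an abelian group and $|X+X|\le K_1|X|$, then $2X-2X$ contains a proper symmetric coset progression of dimension $O(\log^6(2K_1))$ and size at least $\exp(-O(\log^7(2K_1)))|X|$.*

**Lemma 9.** *There is an absolute $C_1\ge1$ such that the following holds with $K=M^{C_1}$. Suppose $X\subset G$ has density $\alpha>0$ and $\sum|\hat1_X|^4\ge\alpha^3/M^9$. Then there is an admissible $\Delta$ with $|\Delta|\le e^M/\alpha$ such that every $\mu$ satisfying part 1 of Proposition 6 has*
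$$\langle1_X,1_X*\mu\rangle\ge2\alpha/K^2.$$

*Proof.* The Balog–Szemerédi–Gowers theorem [TV, §2.5] gives $X'\subset X$ with $|X'|\ge|X|/K_1$ and $|X'+X'|\le K_1|X'|$, where $K_1=M^{O(1)}$. Choose $C_1$ so that $K\ge2K_1^3$.

Sanders's theorem gives a proper coset progression
$$Q=H_0+\Big\{\sum_{i\le d}n_ix_i:|n_i|\le N_i\Big\}\subset2X'-2X'.$$
Here the $N_i$ are positive integers, $d\ll\log^6M$, and $|Q|\ge e^{-O(\log^7M)}|X|$.

Let $\sigma$ be uniform on $Q$, and put $\Delta=\{\chi:|\hat\sigma(\chi)|\ge1/K\}$. By Parseval, $|\Delta|\le K^2|G|/|Q|\le e^M/\alpha$.

The Plünnecke–Ruzsa inequality gives $|X'+Q|\le K_1^5|X'|$. By Cauchy–Schwarz,
$$\|1_X*\sigma\|_2^2\ge\|1_{X'}*\sigma\|_2^2\ge\alpha/K_1^6\ge4\alpha/K^2.$$
Characters outside $\Delta$ contribute at most $\alpha/K^2$ to the left side. Hence $\sum_\Delta|\hat1_X|^2\ge3\alpha/K^2$, which implies the assertion about $\mu$.

It remains to prove admissibility. Put $c=100(d+1)$ and consider the model
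$$\big\{(\chi,(cN_i\theta_i)_{i\le d}):\ \chi\in H_0^\perp,\ \theta\in\mathbb R^d,\ \chi(x_i)=e(\theta_i)\text{ for all }i\big\}.$$
If an element lies over $[-1,1]^d$, then $\sum N_i|\theta_i|\le1/100$. In that case $\chi\in\Delta$, and $\chi$ determines $\theta$. Taking differences, at most $|\Delta|$ elements lie over any unit cube. So $\rho\le3^d|\Delta|$.

Conversely, $\hat\sigma$ is $1_{H_0^\perp}$ times a product of normalized Dirichlet kernels. So each $\chi\in\Delta$ has a lift with $N_i|\theta_i|\le K$ for all $i$, and hence has norm at most $c^2K$. Shrink all directions by the factor $c^2KM$. Then $\Delta\subset\mathcal N(1/M)$ and
$$\rho\le(3c^2KM)^d|\Delta|\le e^M|\Delta|.\qquad∎$$

**Proof of Theorem 2.** Take
$$M=\max(M_0,\|1_A\|_W+1),\qquad a=|\hat1_A|+1_{\{0\}},\qquad\varepsilon=1/(10K^2).$$
With $\alpha=|A|/p$, Hölder's inequality gives $\sum|\hat1_A|^4\ge\alpha^3/M^2$. Apply Lemma 9, then Proposition 6, then Lemma 8 with $u=g=1_A$ and $\theta=\varepsilon$.

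Some $x$ has $1_A*\mu(x)\ge2/K^2>5\varepsilon$, so $g'(x)=1$. Thus $A$ has density greater than $1/2$ on $x+H$. This rules out $H=G$, so $H=\{0\}$ and $|B|=1$. Since $D\ll\log M$, part 2 gives
$$\log|A|\ll M\log^6M.$$
Finally $\|1_A\|_W\ge1$, so $M\ll\|1_A\|_W$, and the theorem follows. ∎

## 6. Proof of Theorem 1

Write $f=1_A$, and redefine $M=\max(M_0,\|f\|_W+1)$. It suffices to represent $f$ using $\exp(O(M\log^9M))$ cosets of at most $2\|f\|_W$ subgroups. With $K$ as in Lemma 9, set
$$a=|\hat f|+1_{\{0\}},\qquad s=\lceil\log_2M\rceil+1,\qquad\delta=K^{-2}M^{-4},\qquad\varepsilon=\delta(20M)^{-s-2}.$$
Then $D\ll\log^2M$. Call $(\mu,H)$ a *regular pair* if it arises from Proposition 6 with these $a$ and $\varepsilon$ and some admissible set, where $H$ is generated by $B$.

**Lemma 10.** *Let $(\mu_i,H_i)$, $1\le i\le k$, be regular pairs, with $k\le2M$. There is an additive group $\mathcal V$ of integer-valued functions containing $f$, with commuting idempotent endomorphisms $\pi_1,\dots,\pi_k$, such that the following holds. For $v\in\mathcal V$, the function $\pi_iv$ is $H_i$-invariant, and*
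$$\sigma\{h:v(x+h)\ne\pi_iv(x)\}\le\delta\qquad\big(x\in G,\ \sigma\in\{\mu_i,m_{H_i}\}\big).\tag{11}$$

In particular, $\pi_iv(x)$ is the majority value of $v$ on $x+H_i$. It does not change when more pairs are added.

*Proof.* For $S\subset\{1,\dots,k\}$, let $f_S$ be the convolution of $f$ with all $m_{H_i}$, $i\in S$. It takes values in $[0,1]$, and $|\hat f_S|\le a$.

By induction using Lemma 8, if $|S|\le s+1$ then $f_S$ is within $5^{|S|}\varepsilon$ of a unique Boolean function $g_S$. Moreover, for $|S|\le s$, any $i$, and $\sigma\in\{\mu_i,m_{H_i}\}$,
$$\sigma\{h:g_S(x+h)\ne g_{S\cup\{i\}}(x)\}\le6\cdot5^s\varepsilon.\tag{12}$$

Let $\mathcal V$ be generated by the $g_S$ with $|S|<s$. We claim that $g_U\in\mathcal V$ also when $|U|=s$. For each $U'\subset U$, consider
$$\sum_{U'\subset S\subset U}(-1)^{|S\setminus U'|}f_S.$$
Its Fourier transform is the restriction of $\hat f$ to those $\chi$ with $\{i\in U:\chi\in H_i^\perp\}=U'$. These $2^s$ sets of characters are disjoint. So for some $U'$ the function has Wiener norm at most $M/2^s\le1/2$.

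Replace each $f_S$ in that sum by $g_S$. The result is integer-valued and has supremum norm at most $1/2+10^s\varepsilon<1$, so it is zero. The coefficient of $g_U$ is $\pm1$, which proves the claim.

There are at most $(3M)^s$ generators, and $6(15M)^s\varepsilon\le\delta$. For $v=\sum_{|S|<s}c_Sg_S$, the union bound and (12) show that
$$\pi_iv:=\sum_{|S|<s}c_Sg_{S\cup\{i\}}\in\mathcal V$$
satisfies (11). It is therefore the majority value of $v$. So $\pi_i$ is well defined, additive and idempotent.

By (12), $\pi_ig_S=g_{S\cup\{i\}}$ also for $|S|=s$. Thus $\pi_i\pi_jg_S=g_{S\cup\{i,j\}}$ on generators, and the maps commute. ∎

We now choose regular pairs successively. Put
$$r_0=f,\qquad b_j=\pi_jr_{j-1},\qquad r_j=r_{j-1}-b_j,\qquad\Omega_j=\bigcup_{i\le j}H_i^\perp.$$
We shall ensure the following at each step.

- **(I)** $b_j$ is a signed sum of $\exp(O(M\log^9M))$ cosets of $H_j$.
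- **(II)** $\sum_{\chi\in\Omega_j\setminus\Omega_{j-1}}|\hat f(\chi)|\ge1/2$.

By (II), there can be at most $2\|f\|_W\le2M-2$ steps. It therefore suffices to show that, after $k\ge0$ steps, we can take another whenever $r:=r_k\ne0$.

*The remainder has large additive energy.* We use a consequence of Cauchy–Schwarz. If $v$ is supported on a proportion at most $\delta$ of every coset of $H$, then
$$\|v*m_H\|_2^2\le\delta\|v\|_2^2.\tag{13}$$

Let $\phi=\sum_{\chi\notin\Omega_k}\hat f(\chi)\chi$. Each $b_i$ is $H_i$-invariant, so $\hat r=\hat f$ off $\Omega_k$. Hence $\|\phi\|_W\le M$ and $\|\phi\|_2\le\|r\|_2$.

Commutativity and idempotence give $\pi_ir=0$ for $i\le k$. By (11) and (13),
$$\|r-\phi\|_2^2\le\sum_{i\le k}\|r*m_{H_i}\|_2^2\le k\delta\|r\|_2^2.\tag{14}$$

Let $X=\operatorname{supp}r$ have density $\alpha$, and put $w=\phi1_X$. Since $k\delta\le1/4$ and $r$ is integer-valued,
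$$\sqrt\alpha\le\|r\|_2\le2\|w\|_2\le2M\sqrt\alpha.\tag{15}$$
As $|w|\le M1_X$, counting additive quadruples gives $\|\hat w\|_{\ell^4}\le M\|\hat1_X\|_{\ell^4}$. By Hölder's inequality,
$$\frac\alpha4\le\langle w,\phi\rangle\le\|\hat w\|_{\ell^4}\|\hat\phi\|_{\ell^{4/3}}\le M\|\hat1_X\|_{\ell^4}\big(\|\phi\|_W\|\phi\|_2\big)^{1/2}.$$
With (15), this yields $\sum|\hat1_X|^4\ge\alpha^3/(2^{10}M^8)\ge\alpha^3/M^9$.

Apply Lemma 9 and Proposition 6 to obtain the next regular pair $(\mu,H)$. Write $b=\pi_{k+1}r$.

*Proof of (I).* By (11), $\|b\|_2^2\le2\|r\|_2^2\le8M^2\alpha$. Since $b$ is integer-valued and $H$-invariant, it is a signed sum of
$$\frac{|G|}{|H|}\,\mathbb E|b|\le8M^2\alpha\,|\Delta|\exp(CMD^3\log^3M)\le\exp(O(M\log^9M))$$
cosets of $H$.

*Proof of (II).* If $b(x)=0$, then $1_X*\mu(x)\le\delta$ by (11). By Lemma 9, the support of $b$ therefore has density at least
$$2\alpha/K^2-\delta\alpha\ge\alpha/K^2.$$
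On the other hand, (13) applies to $r-b$, and $\|r-b\|_2\le3\|r\|_2$. Using (14) and (15),
$$\|\phi*m_H-b\|_2\le\|\phi-r\|_2+\|(r-b)*m_H\|_2\le(\sqrt k+3)\sqrt\delta\,\|r\|_2\le\frac{\sqrt\alpha}{2K}.$$
Since $|b|\ge1$ on its support, it follows that $\|\phi*m_H\|_\infty\ge1/2$. The Fourier transform of $\phi*m_H$ is the restriction of $\hat f$ to $H^\perp\setminus\Omega_k$, so (II) holds.

The process thus ends with $r_k=0$ and $f=b_1+\dots+b_k$, where $k\le2\|f\|_W$. ∎

## 7. Proof of Theorem 3

In this section $K$ and $\delta$ are as in Theorem 3.

**Part (a).** We first find a window on which the Wiener norm is $O(K)$. Let $Z=\lfloor\sqrt N\rfloor$. Fix a smooth $\psi:\mathbb R\to[0,1]$, supported in $(0,5)$ and equal to $1$ on $[1,4]$. Put
$$S_j(\theta)=\sum_{n\in A}\psi(n/Z-j)e(n\theta),$$
which vanishes for $j\le-5$. By Poisson summation,
$$\sum_jS_j(\theta)e(jt)=\sum_{k\in\mathbb Z}\hat\psi(t+k)\,S_A\Big(\theta+\frac{t+k}Z\Big).$$
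For each $t$, the right side has $L^1$ norm $O(\|S_A\|_1)$ in $\theta$.

Hardy's inequality states that $\sum_{j\ge0}|c_j|/(j+1)\le\pi\int_0^1|\sum_{j\ge0}c_je(jt)|\,dt$. Apply it in $t$ and integrate in $\theta$ to get
$$\sum_{j\ge-4}\frac{\|S_j\|_1}{j+5}\ll K\log N.$$
Hence $\|S_j\|_1\ll K$ for some $0\le j\le Z-5$.

On $G=\mathbb Z/5Z\mathbb Z$ define, for $0\le x<5Z$,
$$u(x)=1_A(x+jZ)\psi(x/Z),\qquad u'(x)=\psi(x/Z)-u(x).$$
Both functions are nonnegative. For a trigonometric polynomial $S$ with frequencies in $[0,n)$, Bernstein's inequality gives
$$\frac1n\sum_{r=0}^{n-1}|S(r/n)|\le\|S\|_1+\frac1n\|S'\|_1\le(1+2\pi)\|S\|_1.$$
So $\|u\|_W\ll K$. Smoothness of $\psi$ gives $\|u+u'\|_W\ll1$.

Apply Proposition 6 with $a=|\hat u|+|\hat u'|$, with $M$ a sufficiently large multiple of $K$ depending on $\delta$, and with $\varepsilon=1/M$. Take $\Delta=\{\chi_1\}$, where $\chi_1(x)=e(x/(5Z))$. The model $\{(n\chi_1,n/M):n\in\mathbb Z\}$ shows that $\Delta$ is admissible. Using least absolute residues, part 1 gives $\mu\{|h|>Z\}\le2M^{-2}$.

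Let $x\in I_0=(2Z,3Z]$. For $|h|\le Z$, one of $u(x+h),u'(x+h)$ is $0$ and the other is $1$. Choose $v\in\{u,u'\}$ with $t:=v*\mu(x)\le1/2$. Part 4 gives
$$t-2M^{-2}-t^2\le t/10+1/M,$$
so $t\le3/M$. Hence there is $g(x)\in\{0,1\}$ with
$$\mu\{h:u(x+h)\ne g(x)\}\le4/M.\tag{16}$$
In particular $|u*\mu(x)-g(x)|\le4/M$.

By the pigeonhole principle and part 2, $B-B$ contains the residue of an integer $q$ with
$$1\le q\le|G|/|B|\le\exp(CM\log^6M).$$
Part 3 shows that $g(x+q)=g(x)$ whenever $x,x+q\in I_0$. So $g$ extends to a $q$-periodic Boolean function on $\mathbb Z$.

Average (16) over $x\in I_0$. We find some $|h|\le Z$ such that $u(x+h)\ne g(x)$ for at most $5Z/M\le\delta Z$ values of $x$. The interval $I_0+h+jZ\subset[1,N]$ has the required property.

**Part (b).** Apply (a) with $\delta/2$ and $K=\max(3,\|S_A\|_1/\log N)$. Suppose the resulting period $q$ is at most $N^c$. Then each residue class modulo $q$ meets the interval in a progression of at least $N^{1/4}$ terms. By hypothesis, every $q$-periodic set differs from $A$ on a proportion at least $\delta$ of the interval, which is a contradiction.

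So $q>N^c$, and $K\log^6K\gg_{c,\delta}\log N$. This gives the stated bound. ∎

## References

[A] A. E. Alsalem, *A proof of the inverse and strong Littlewood conjectures*, arXiv:2612.03970.

[Ch] D. Chen, *A counterexample to Wooley's $L^1$ question for Beatty sequences*, arXiv:2611.01494.

[Co] P. J. Cohen, *On a conjecture of Littlewood and idempotent measures*, Amer. J. Math. 82 (1960), 191–212.

[GK] B. Green and S. Konyagin, *On the Littlewood problem modulo a prime*, Canad. J. Math. 61 (2009), 141–164.

[GS] B. Green and T. Sanders, *A quantitative version of the idempotent theorem in harmonic analysis*, Ann. of Math. 168 (2008), 1025–1054.

[H] B. Hanson, *Littlewood's problem for sets with multidimensional structure*, Int. Math. Res. Not. (2021).

[K] S. V. Konyagin, *On the Littlewood problem*, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 243–265.

[KS] S. V. Konyagin and I. D. Shkredov, *A quantitative version of the Beurling–Helson theorem*, Funct. Anal. Appl. 49 (2015), 110–121.

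[MPS] O. C. McGehee, L. Pigno and B. Smith, *Hardy's inequality and the $L^1$ norm of exponential sums*, Ann. of Math. 113 (1981), 613–618.

[S1] T. Sanders, *The Littlewood–Gowers problem*, J. Anal. Math. 101 (2007), 123–162.

[S2] T. Sanders, *On the Bogolyubov–Ruzsa lemma*, Anal. PDE 5 (2012), 627–655; arXiv:1011.0107.

[S3] T. Sanders, *Boolean functions with small spectral norm, revisited*, Math. Proc. Cambridge Philos. Soc. 167 (2019), 335–344.

[S4] T. Sanders, *Bounds in Cohen's idempotent theorem*, J. Fourier Anal. Appl. 26 (2020); arXiv:1610.07092.

[TV] T. Tao and V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.

[W] T. D. Wooley, *Subconvex $L^p$-sets, Weyl's inequality, and equidistribution*, J. Inst. Math. Jussieu 25 (2026), 2919–2959; arXiv:2508.13384.
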